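\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\KK}{\mathbb K}
\newcommand{\g}{\mathfrak g}
\newcommand{\bb}{\mathfrak b}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\gr}{\operatorname{gr}}
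\newcommand{\vp}{\varpi}

\begin{document}

\title[Algebraicity of Hecke eigenvalues]
{Algebraicity of Hecke eigenvalues for curves over $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F70, 14D24, 14H60, 22E50}

\begin{abstract}
Let $G$ be a split semisimple group and let $X$ be a curve over a $p$-adic field, with a rational point. We show that the Hecke operators of the analytic Langlands program act locally finitely on the Schwartz space of half-densities on the stack of (parabolic) $G$-bundles. Hence the eigenvalues of every Hecke eigenvector lie in a number field, as predicted by Kontsevich. There are no conditions on the type of $G$, on $p$, or on the reduction of $X$.

We also study square-integrable half-densities. Whenever the Hecke operators are bounded, normal and commuting, their spectrum is pure point, algebraic and stable under the Galois action.
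\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The papers \cite{EFK1,BK2} attach Hecke operators to a split semisimple group $G$ and a curve $X$ over a local field $F$. They act on half-densities on the moduli of $G$-bundles. For $F=\C$ their spectrum should be described by opers. For non-archimedean $F$, a first question is what kind of numbers the eigenvalues are. Kontsevich \cite{Kon} conjectured that they are algebraic. Etingof, Frenkel and Kazhdan \cite{EFK3} made the stronger conjecture that a test function generates a finite dimensional Hecke module. In this paper we prove such finiteness for the whole Schwartz space of \cite{BK2}, for every $G$.

This is a counterpart of the work of Kazhdan, Solleveld and Varshavsky \cite{KSV} on square-integrable representations of $p$-adic groups, and we follow their strategy. One realizes the objects in a space with a rational structure and shows that there are only finitely many of them at each level. Their orbits under $\Aut(\C)$ are then finite, so they are algebraic. In \cite{KSV} the finiteness comes from the theory of the Bernstein centre. Here we have to construct a notion of level, and prove the finiteness directly.

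\subsection{Notations}
\begin{enumerate}
\item $F$ is a finite extension of $\Q_p$, with integers $O$, uniformizer $\vp$ and residue field $k$ of cardinality $q$. We put $K=\Q(\sqrt q)\subset\C$. The Haar measure on $F$ gives $O$ volume $1$.
\item $G$ is a split semisimple $F$-group. Its adjoint group $G_{\rm ad}$ is split over $\Z$, with maximal torus $T$ and Lie algebra $\g=\bigoplus_\gamma\g_\gamma$. Here $\gamma$ runs over the roots and $0$.
\item $X$ is a smooth projective geometrically connected $F$-curve of genus $g$, and $D\subset X(F)$ is a set of $m\ge0$ points, with $2g-2+m>0$. We assume that $X$ has a point over an unramified extension of $F$, for instance $X(F)\neq\emptyset$.
\item $\Bun$ is the stack of $G$-bundles on $X$ with Borel reductions at $D$.
\item For $E\in\Bun(F)$, $\g_E\subset\ad E$ is the sheaf of sections whose values at $D$ lie in the given Borel subalgebras.
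\item $\cS$ is the Schwartz space of half-densities on $\Bun$. The Hecke operators on $\cS$ are denoted $T_{\lambda,x}$, where $\lambda$ is a dominant cocharacter of $G$ and $x$ is a closed point of $X\setminus D$.
\item For coherent sheaves killed by a power of $\vp$, the numbers $h^i$ and $\chi$ are computed with lengths over $O$.
\end{enumerate}

\subsection{Results}

Our first result concerns the Schwartz space.

\begin{theorem}\label{T1}\textup{(see Paragraph \ref{par:S})}
\begin{enumerate}
\item $\cS$ is a union of finite dimensional subspaces which are defined over $K$ and stable under all the operators $T_{\lambda,x}$.
\item The eigenvalues of a joint eigenvector, in $\cS$ or in its linear dual, generate a number field. In both spaces, the set of systems of eigenvalues is stable under $\Aut(\C/K)$.
\end{enumerate}
\end{theorem}

For the second result, suppose that $G$ is adjoint and that $\Bun$ has a dense open substack $\Bun^\circ$ which is a variety. Let $\cH$ be the space of square-integrable half-densities on $\Bun^\circ(F)$. It is conjectured in \cite{EFK1} that the Hecke operators are compact, normal and commuting on $\cH$.

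\begin{theorem}\label{T2}\textup{(see Paragraph \ref{par:L2})}
Let $\mathcal T$ be a set of Hecke operators which are bounded on $\cH$.
\begin{enumerate}
\item Every locally constant compactly supported half-density on $\Bun^\circ(F)$ generates a finite dimensional $\mathcal T$-module.
\item Suppose that the operators in $\mathcal T$ are normal and commute. Then $\cH$ has an orthonormal basis of joint eigenvectors, obtained from $\cS$ by integration. Each system of eigenvalues in $\cH$ generates a number field, and $\Aut(\C/K)$ permutes these systems.
\end{enumerate}
\end{theorem}

For $G=\mathrm{PGL}_2$, $X=\PP^1$ and $m\geq4$, the minuscule Hecke operators at rational points are compact, self-adjoint and commuting \cite{EFK2}. This gives:

\begin{corollary}\label{C3}
For $\mathrm{PGL}_2$ and $\PP^1$ with any number $m\ge4$ of parabolic points, the eigenvalues of these operators on $\cH$ are algebraic.
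\end{corollary}

Corollary \ref{C3} was known for $m=4$, by explicit computation \cite{Kon,EFK2}. (The Haar measure used in \cite{EFK2} contains a factor $\log q$, which ours does not.) We do not prove boundedness on $\cH$ in any new case. Nor do we treat local function fields, since we use the exponential map.

Several ingredients come from earlier work. For curves with good reduction, Braverman, Kazhdan and Polishchuk \cite{BKP} relate $\cS$ to functions on bundles over $O/\vp^n$, compatibly with Hecke operators. Our subspaces of level $n$ extend that idea to arbitrary reduction. Braverman and Kazhdan \cite[\S3]{BK2} observed that very unstable bundles do not contribute to $\cS$. We need to remove such bundles \emph{without raising the level}. We do so with a version of Langton's algorithm \cite{Lan}, run on Moy--Prasad norms \cite{MP}. The resulting statement resembles Howe's finiteness theorem \cite{How}.

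Here is an outline of the paper. Section \ref{sec:2} recalls the definitions and introduces normed bundles and their height. In Section \ref{sec:3} each normed bundle gives a vector of level $n$ in $\cS$. These vectors span a Hecke module, and only finitely many of them have height below a given bound. Section \ref{sec:4} shows that a vector of large height is a combination of vectors of smaller height. Theorems \ref{T1} and \ref{T2} are deduced in Section \ref{sec:5}.

\section{Preliminaries about half-densities and norms}\label{sec:2}

\subsection{The Schwartz space}

For $E\in\Bun(F)$ put $\det T_E=\det R\Gamma(X,\g_E)^{-1}$. Let $\Lambda_E$ be the complex line spanned by symbols $|\xi|^{1/2}$, for nonzero $\xi\in\det T_E$, with $|c\xi|^{1/2}=|c|^{1/2}|\xi|^{1/2}$. It is dual to the line of half-densities at $E$.

The stack $\Bun$ is an increasing union of open substacks $[Z/\GL_r]$, with $Z$ a smooth variety. Consider the $\GL_r(F)$-coinvariants in the space of locally constant compactly supported $\Lambda$-valued measures on $Z(F)$. By definition \cite{GK}, \cite[\S2]{BK2}, $\cS$ is the direct limit of these spaces. The measures whose densities in algebraic trivializations are $K$-valued define a $K$-form of $\cS$.

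A family of bundles $E_v$ over an $F$-analytic manifold $V$ is \emph{versal} if it is locally pulled back along analytic maps $V\to Z(F)$, and its Kodaira--Spencer maps $T_vV\to H^1(X,\g_{E_v})$ are onto. Locally, this gives a submersion $\GL_r(F)\times V\to Z(F)$.

Let $\mu$ be a locally constant compactly supported $\Lambda$-valued measure on $V$. Multiply it by a locally constant compactly supported probability measure on $\GL_r(F)$, and push it forward to $Z(F)$. The resulting class $[V,\mu]\in\cS$ does not depend on the choices. For the pullback of the family along a submersion $\pi:V'\to V$ we have
\begin{equation}\label{eq:push}
[V',\mu']=[V,\pi_*\mu'].
\end{equation}

\subsection{Hecke operators}

Let $Y$ be the $F$-variety of modifications $E^y$ of $E$ at $x$, of type at most $\lambda$. It is the Weil restriction of a form of a Schubert variety. The line $L_y=\det T_E\otimes(\det T_{E^y})^{-1}$ depends only on the restrictions of the bundles to the formal neighbourhood of $x$.

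\begin{theorem}\textup{\cite{BD,Fal,BK1}, see \cite[\S5]{BK2}}
The variety $Y$ is projective and Gorenstein, with rational singularities. A local parameter at $x$ determines an isomorphism $L\cong\omega_Y^{\otimes2}$.
\end{theorem}

Thus $\Lambda_E=\Lambda_{E^y}\otimes|\omega_Y|_y$, and locally constant sections of $|\omega_Y|$ are finite measures on $Y(F)$. They have monomial densities on a log resolution. So a $K$-valued section gives $K$-valued masses to compact open sets.

Fix $j$ large with respect to $\lambda$. Consider a family $E_v$ whose restriction to the $j$-th infinitesimal neighbourhood of $x$ is identified with that of $E$. Assume that its Kodaira--Spencer maps are onto $H^1(X,\g_{E_v}(-jx))$. The classes of such families span $\cS$. For $y\in Y(F)$ the modified family $E_v^y$ is versal, and $\mu$ becomes a measure $\mu^y$ for this family, with coefficients in $|\omega_Y|_y$. Its image on $Z(F)$ can be taken locally constant in $y$. The Hecke operator is given by
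\begin{equation}\label{eq:Hecke}
T_{\lambda,x}[V,\mu]=\int_{Y(F)}[V,\mu^y].
\end{equation}
Up to $\lambda\mapsto-w_0\lambda$, this is the operator of \cite{BK2,EFK1}. It is defined over $K$. Changing the local parameter multiplies it by a power of $q^{1/2}$.

\subsection{Normed bundles}

A \emph{coordinate} is a finite map $f:X\to\PP^1_F$ such that the preimage of the disc $|t|\le1$ avoids $D$ and equals $\mathrm{Sp}\,F_1\langle t\rangle$, for an unramified extension $F_1/F$.

\begin{lemma}\label{lem:coord}
Every $E\in\Bun(F)$ is trivial over $f^{-1}\{|t|\le1\}$ for some coordinate $f$.
\end{lemma}
\begin{proof}
By Steinberg's theorem, $G$-torsors over the maximal unramified extension of $F$ are trivial. So the total space of $E$ has a point over an unramified extension $F_1$, which we take of degree $>2g$. By smoothness, $E$ is trivial at all points of a nonempty open subset of $X(F_1)$. One of them gives a closed point $o\notin D$ with residue field exactly $F_1$. The linear system $|o|$ has no base points, so $o=f^{-1}(0)$ for some $f$. As $f$ is \'etale at $o$, it remains to rescale $t$.
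\end{proof}

We fix a coordinate $f$, and regard bundles on $X$ as bundles on $\PP^1_F$ by means of $f_*$. Put $\PP=\PP^1_O$, and let $\eta$ be the generic point of its special fibre. Let $\KK$ be the completion of $F(t)$ at $\eta$. The completion of $F(X)$ at $\eta$ is $\KK_1=\KK\otimes_FF_1$. Its residue field is $\kappa=k_1(t)$, where $k_1$ is the residue field of $F_1$.

A \emph{lattice} in a vector bundle $\cV$ on $\PP^1_F$ is an extension of $\cV$ to a vector bundle on $\PP$. Reflexive sheaves on $\PP$ are locally free, so lattices in $\cV$ correspond bijectively to lattices in the $\KK$-vector space $\cV_\KK$.

A \emph{norm} $b$ on $\cV$ is a norm on $\cV_\KK$ which has an orthogonal basis with norms in $q^\Q$. The conditions $|\xi|\le q^{-r}$ and $|\xi|<q^{-r}$ define lattices $\cV_r\supset\cV_{r+}$. We call $\cV_0$ the \emph{unit lattice}. Multiplication by $\vp$ identifies $\cV_r$ with $\cV_{r+1}$. The sheaf
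\[
\gr b=\bigoplus\nolimits_{r\in\Q/\Z}\cV_r/\cV_{r+}
\]
is a vector bundle on $\PP^1_k$, of the same rank $M$ and the same degree as $\cV$. Write $\gr b\cong\bigoplus_i\cO(d_i)$ with $d_1\ge\dots\ge d_M$. We call $d=(d_i)$ the \emph{type} of $b$ and $\sum d_i^2$ its \emph{height}.

\begin{lemma}\label{lem:height}
Let $\cW$ be a bundle on $\PP^1_k$, filtered with quotients $\cO(d_i)$. Then its height is at most $\sum d_i^2$. The inequality is strict if $h^0(\cW(j))<\sum h^0(\cO(d_i+j))$ for some $j$.
\end{lemma}
\begin{proof}
We have $h^0(\cW(j))\le\sum_i h^0(\cO(d_i+j))$ for all $j$. Sum over $j\le J$, with $J$ large, and use $\sum_{j\le J}h^0(\cO(d+j))=\frac12(d+J+1)(d+J+2)$.
\end{proof}

\begin{definition}
A norm $b$ on $\g_E$ is a \emph{$G$-norm} if there are a trivialization of $E$ over $\KK_1$ and a $\beta\in X_*(T)\otimes\Q$ with the following property. A weight basis of $\g$ over $\Z$ is orthogonal over $\KK_1$, and its vectors of weight $\gamma$ have norm $q^{-\langle\gamma,\beta\rangle}$. The pair $(E,b)$ is then called a \emph{normed bundle}.
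\end{definition}

These are the norms of Moy and Prasad \cite{MP}. They satisfy $|[\xi,\xi']|\le|\xi||\xi'|$. The trivialization identifies the generic fibre of $\gr b$ with $\g\otimes\kappa$, graded by $\langle\gamma,\beta\rangle\bmod\Z$.

\section{Subspaces of bounded level}\label{sec:3}

\subsection{Regluing}

Cover $\PP^1_k$ by $U_0=\{t\ne\infty\}$ and $U_1=\{t\ne0\}$. This gives a formal covering of $\PP$, and a covering of $X$ by affinoids $X_0,X_1$ with intersection $X_{01}$. For a lattice $\bb$, the complex $C^0(\bb)\to C^1(\bb)$ of $\vp$-adically complete \v Cech cochains computes $R\Gamma(\PP,\bb)$.

A lattice $\bb$ in $\g_E$ gives a generator $\xi$ of $\det R\Gamma(\PP,\bb)^{-1}$, unique up to a unit. We put $v(\bb)=|\xi|^{1/2}\in\Lambda_E$. For $\bb'\subset\bb$ we have
\begin{equation}\label{eq:v}
v(\bb)=q^{-\chi(\bb/\bb')/2}\,v(\bb').
\end{equation}

A \emph{Lie lattice} is a lattice $\bb$ in $\g_E$ which is closed under the bracket and is contained in the unit lattice of a $G$-norm. For large $n$, depending only on $G$ and $F$, every $z\in C^1(\bb)$ defines an automorphism $\exp(\vp^nz)$ of $E$ over $X_{01}$. Write
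\[
\exp(\vp^nz)\exp(\vp^nz')=\exp(\vp^n(z*z')).
\]

We fix an integer $\ell\ge1$, which will be specified in Paragraph \ref{par:G}. From now on $n$ is so large that the series $z*z'-z-z'$ and $\exp(\vp^n\ad z)-1$ are $\vp^{2\ell+2}$ times convergent series with integral coefficients.

Let $E_z$ be the bundle obtained by regluing $E|_{X_0}$ and $E|_{X_1}$ by $\exp(\vp^nz)$. It is algebraic by GAGA, and the same holds in families. Sections of $\g_{E_z}$ are pairs with $\xi_0=\exp(\vp^n\ad z)\xi_1$. We identify $E_z$ with $E$ over $X_1$, so that $(E_z)_{z'}=E_{z*z'}$.

We use the same letters for lattices and norms on $\g_E$ and for their transports to $\g_{E_z}$. By the choice of $n$, regluing has the following properties.
\begin{itemize}
\item[(R1)] It preserves every lattice between $\vp^\ell\bb$ and $\vp^{-\ell}\bb$, and does not change its reduction modulo $\vp$. It does not change the quotient of two such lattices, one contained in the other.
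\item[(R2)] Let $\bb$ be the unit lattice of $b$, and let $b'$ be a norm within a factor $q^{\ell}$ of $b$. Then regluing preserves $b'$ and does not change $\gr b'$.
\end{itemize}
Two pairs $(E,\bb)$, or two normed bundles, are \emph{equivalent} if one is isomorphic to a regluing of the other. For normed bundles we reglue by cochains of the unit lattice.

\begin{definition}
A \emph{frame} for $\bb$ is a restricted power series $s\in C^1(\bb)\langle a_1,\dots,a_N\rangle$ which is affine-linear modulo $\vp$, and whose linear part maps $k^N$ onto $H^1(\bb/\vp\bb)$.
\end{definition}

By Nakayama's lemma, the family $E_{s(a)}$ over $O^N$ is versal. Its lattices form a vector bundle over $\PP^1_{O\langle a\rangle}$, so their vectors $v(\bb)$ form a locally constant section of $\Lambda$. We put
\[
e(E,\bb)=[O^N,\,v(\bb)\,da]\in\cS .
\]
This vector is defined over $K$. When $\bb$ is the unit lattice of $b$, we also write $e(E,b)$.

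\begin{lemma}\label{lem:straight}
Let $s$ be a frame and $z\in C^1(\bb)\langle a'\rangle$. Choose $\alpha_0\in O\langle a'\rangle^N$ such that $s(\alpha_0)-z$ is a coboundary modulo $\vp$. There exist $\alpha\equiv\alpha_0\pmod\vp$ and $(\zeta_0,\zeta_1)\in C^0(\bb)\langle a'\rangle$ with
\[
s(\alpha)=(-\zeta_0)*z*\zeta_1 .
\]
In particular the families $E_z$ and $E_{s(\alpha)}$ are isomorphic, together with the lattices and norms in \textup{(R1)} and \textup{(R2)}.
\end{lemma}
\begin{proof}
The equation can be solved modulo $\vp$, by the choice of $\alpha_0$. Suppose it holds modulo $\vp^j$. Add $\vp^j(\delta,\delta_0,\delta_1)$ to $(\alpha,\zeta_0,\zeta_1)$. Modulo $\vp^{j+1}$, the difference of the two sides changes by $\vp^j(s_{\rm lin}(\delta)+\delta_0-\delta_1)$. This expression takes every value modulo $\vp^{j+1}$ that is divisible by $\vp^j$. So we can solve the equation by successive approximation.
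\end{proof}

\begin{lemma}\label{lem:sub}
\begin{enumerate}
\item $e(E,\bb)$ depends only on the equivalence class of $(E,\bb)$.
\item Let $\bb'$ be a Lie lattice with $\vp^\ell\bb\subset\bb'\subset\bb$, and put $W=\bb/\bb'$. Then
\[
e(E,\bb)=q^{-\chi(W)/2-h^1(W)}\sum_{u\in H^1(W)}e(E_u,\bb'),
\]
where $E_u=E_z$ for any $z\in C^1(\bb)$ which maps to $u$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $s$ and $s'$ be frames. Then $s(a)+s'(a')$ is a frame too. By Lemma \ref{lem:straight}, its family is the pullback of $E_{s(a)}$ along a map $\alpha(a,a')\equiv a+\alpha_1(a')\pmod\vp$, with $\alpha_1$ affine-linear. For fixed $a'$, this map is an isometric analytic automorphism of $O^N$. So $\alpha$ is a submersion which preserves Haar measure. By \eqref{eq:push}, the frames $s+s'$ and $s$ give the same vector, and by symmetry so does $s'$. Finally, if $s$ is a frame on $E_z$, then $z*s$ is a frame on $E$ with the same family.

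(2) If $z,z'$ have the same image in $H^1(W)$, then $z'=(-\zeta_0)*z*\zeta_1*z''$ with $z''\in C^1(\bb')$. So $e(E_z,\bb')=e(E_{z'},\bb')$ by part (1).

Choose linear frames $s$ for $\bb$ and $s'$ for $\bb'$. We compute $e(E,\bb)$ with the frame $s(a)+s'(a')$. On a coset $a=a_0+\vp^\ell a_1$ this frame equals $s(a_0)*s''(a_1,a')$, where
\[
s''\equiv\vp^\ell s(a_1)+s'(a')\pmod{\vp\bb'}.
\]
Hence $s''$ is a frame for $\bb'$ on $E_{s(a_0)}$. By \eqref{eq:v}, $e(E,\bb)$ is $q^{-\chi(W)/2}$ times the average of the $e(E_{s(a_0)},\bb')$ over $a_0\in(O/\vp^\ell)^N$. That group maps onto $H^1(W)$ by a homomorphism.
\end{proof}

\subsection{Stability under Hecke operators}

Let $\cS_{f,n}\subset\cS$ be the span of the vectors $e(E,b)$, for all normed bundles $(E,b)$.

\begin{proposition}\label{prop:Hecke}
\begin{enumerate}
\item $T_{\lambda,x}\,e(E,b)$ is a finite linear combination of vectors $e(E^y,b)$, with positive coefficients in $K$.
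\item $\cS$ is the sum of the spaces $\cS_{f,n}$, over all $f$ and all large $n$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Modification does not change $E$ over $\KK_1$, so $(E^y,b)$ is a normed bundle. Let $\bb^y$ be its unit lattice. Let $\mathcal I$ be the ideal of the closure of $f(x)$ in $\PP$. This closure meets the special fibre in one point. If that point lies in $U_0\cap U_1$, we remove it from $U_1$. Lemma \ref{lem:sub}.(1) holds for the new covering, and old frames restrict to frames. So the vectors $e(\cdot,\cdot)$ do not change.

For large $j$ we have $\mathcal I^j\bb\subset\bb^y$ for all $y$. All these lattices have the same module $C^1$. Hence a linear frame $s$ for $\mathcal I^j\bb$ is a frame for $\bb$ and for every $\bb^y$.

The regluing takes place away from $x$, so it commutes with modification at $x$, and we can use the family $E_{s(a)}$ in \eqref{eq:Hecke}. The ratio $v(\bb)/v(\bb^y)\in|\omega_Y|_y$ is determined by the $O$-modules $\bb/\mathcal I^j\bb$ and $\bb^y/\mathcal I^j\bb$. These are supported on the closure of $f(x)$, so the ratio does not depend on $a$. It is a positive, locally constant, $K$-valued section $\nu$ of $|\omega_Y|$. Therefore
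\[
T_{\lambda,x}\,e(E,b)=\int_{Y(F)}e(E^y,b)\,d\nu(y).
\]
The integrand is locally constant and $Y(F)$ is compact.

(2) It suffices to treat $[V,\mu]$ with $\mu$ supported near a point of $V$. Let $E$ be the bundle at that point. By Lemma \ref{lem:coord}, $E$ has a $G$-norm $b$ for some $f$. Take a linear frame $s$ for its unit lattice. The manifold of isomorphisms between members of the two versal families maps submersively to $V$ and to $O^N$. So by \eqref{eq:push}, $[V,\mu]=[O^N,\mu_1]$ with $\mu_1$ supported near $0$.

For large $j$, $\mu_1$ is a combination of restrictions of $v(\bb)\,da$ to cosets $a_0+\vp^jO^N$. We have $s(a_0+\vp^ja)=s(a_0)*\vp^js'(a)$ for a frame $s'$. So each coset contributes a multiple of the vector $e(E_{s(a_0)},b)$ of level $n+j$.
\end{proof}

\subsection{Bundles of bounded height}

\begin{proposition}\label{prop:finite}
Normed bundles of bounded height give only finitely many equivalence classes of pairs $(E,\bb)$, with $\bb$ the unit lattice.
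\end{proposition}
\begin{proof}
Suppose that we have an infinite sequence of inequivalent pairs $(E_j,\bb_j)$. Let $\cV_j$ be the unit lattice in $\ad E_j$. It is a sheaf of Lie algebras over the unit lattice $\mathcal R$ of $f_*\cO_X$. By Lemma \ref{lem:height} the $\bb_j/\vp\bb_j$ have finitely many splitting types. So do the $\cV_j/\vp\cV_j$, because the equation of the closure of $f(D)$ multiplies $\cV_j$ into $\bb_j$.

Modulo any power of $\vp$, there are therefore finitely many isomorphism classes of such Lie algebras. Pass to a subsequence and apply Grothendieck's existence theorem. We obtain a Lie algebra $\cV$ over $\mathcal R$, locally free on $\PP$, with $\cV/\vp^j\cong\cV_j/\vp^j$.

The discriminants at $\eta$ of the Killing forms of the $\cV_j$ have bounded valuation. So the Killing form of $\cV_F$ is generically nondegenerate. As $\cV_F$ is a vector bundle of degree $0$ on $X$, the form is nondegenerate everywhere.

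Next we lift the isomorphisms, by the argument of Maranda \cite{Mar}. Over $X_i$ the module $\cV_F$ is projective. So some power $\vp^c$ kills the functor $\mathrm{Ext}^1_{\mathcal R}(\cV,-)$ on the formal open set $U_i$. Hence the isomorphism $\cV/\vp^{j-c}\cong\cV_j/\vp^{j-c}$ lifts to an $\mathcal R$-linear isomorphism $\phi_{ij}:\cV\to\cV_j$ over $U_i$.

The brackets pulled back by $\phi_{ij}$ converge to the bracket of $\cV$. Semisimple Lie algebras satisfy $H^2(\g,\g)=0$, so the orbit map from $\GL(\cV_F)$ to the scheme of Lie brackets is smooth \cite{NR}. A smooth map is open on points with values in an affinoid algebra \cite[\S5.4]{GR}. So we can correct the $\phi_{ij}$ by automorphisms tending to $1$, and make them isomorphisms of Lie algebras.

Flag varieties are compact, so we may assume that the Borel subalgebras at $D$ converge. After another correction of $\phi_{1j}$, by exponentials of sections tending to $0$, they are independent of $j$.

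Now $\phi_{0j}^{-1}\phi_{1j}$ is a Lie algebra automorphism over $X_{01}$ which tends to $1$. It equals $\exp(\ad z_j)$ with $z_j\to0$. So for large $j$, a regluing of $E_j$ by an element of $C^1(\bb_j)$ has adjoint bundle $\cV_F$, with the fixed lattice and the fixed Borel subalgebras.

Only finitely many $G$-bundles have an adjoint bundle identified with $\cV_F$. Indeed, $G$ has finitely many outer automorphisms, and the \'etale cohomology group $H^1(X,Z(G))$ is finite because $F$ is $p$-adic. This is a contradiction.
\end{proof}

\section{Lowering the height}\label{sec:4}

The goal of this section is the following result.

\begin{theorem}\label{thm:lower}
There is a constant $h_0$, depending on $f$, with the following property. For every normed bundle $(E,b)$ of height $>h_0$, the vector $e(E,b)$ is a $K$-linear combination of such vectors of smaller height.
\end{theorem}

\subsection{A flow on norms}

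In this paragraph, $b$ is a norm of type $d$ on any vector bundle $\cV$ over $\PP^1_F$.

\begin{lemma}\label{lem:normal}
There are bases $(e_i^0)$ of $\cV$ over $F\langle t\rangle$ and $(e_i^1)$ over $F\langle t^{-1}\rangle$, orthogonal for $b$, such that
\[
e_j^1=t^{d_j}\Big(e_j^0+\sum\nolimits_iz_{ij}e_i^0\Big),\qquad |z_{ij}e_i^0|<|e_j^0|,
\]
and $z_{ij}$ is an $F$-linear combination of the $t^l$ with $d_i-d_j<l<0$.
\end{lemma}
\begin{proof}
Split each summand of $\gr b$ into line bundles, and lift their standard generators. This gives everything except the last condition. Changing the two bases removes the terms $t^l$ of $z_{ij}$ with $l\ge0$ or $l\le d_i-d_j$. The new unwanted terms are smaller by a factor at most $|z|<1$, where $|z|$ is the operator norm. We iterate and take the limit.
\end{proof}

In particular $z_{ij}=0$ unless $d_i<d_j$. Fix $w\in\Z^M$ such that $w_i>w_j$ implies $d_i>d_j$. The \emph{$w$-filtration} of $\gr b$ has $j$-th step $\bigoplus_{w_i\ge j}\cO(d_i)$. It is canonical, being a reindexed part of the Harder--Narasimhan filtration.

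An orthogonal basis $(e_i)$ of $\cV_\KK$ is \emph{adapted} if, for every $j$, the $e_i$ with $w_i\geq j$ span the generic fibre of the $j$-th step. Such a basis defines norms $b_\tau$, for rational $\tau\ge0$. They have the same orthogonal basis, and
\[
|e_i|_\tau=q^{-w_i\tau}|e_i|.
\]
We call $\tau$ \emph{critical} if $|e_i|_\tau/|e_j|_\tau\in q^\Z$ for some $i,j$ with $w_i\ne w_j$. The critical times form a discrete subset of $\Q$, which does not depend on the adapted basis.

The family $(b_\tau)_{0\le\tau\le\tau_1}$ is a \emph{flow line} if, for all $\tau<\tau_1$, the norm $b_\tau$ has type $d$ and the basis is adapted to it.

\begin{lemma}\label{lem:flow}
\begin{enumerate}
\item Two adapted bases give the same norms $b_\tau$ up to and including the first positive critical time. Hence two flow lines from $b$ agree wherever both are defined.
\item There is a flow line from $b$ which runs up to a time $\tau^*\in\Q_{>0}\cup\{\infty\}$, such that either $\tau^*=\infty$ or $b_{\tau^*}$ has smaller height than $b$.
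\item If $\tau^*=\infty$, then $\cV$ is a direct sum of subbundles $\cV^j$, orthogonal for every $b_\tau$. On $\cV^j$ we have $|\cdot|_\tau=q^{-j\tau}|\cdot|$, and $b$ has type $(d_i)_{w_i=j}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Write $e_j'=\sum c_{ij}e_i$, and consider the ratio $|c_{ij}e_i|_\tau/|e_j'|'_\tau$. It is at most $1$ for $\tau=0$. It increases with $\tau$ only if $w_i<w_j$. In that case it starts below $1$, and can reach $1$ only at a critical time. So $|\cdot|_\tau\le|\cdot|'_\tau$ until then, and by symmetry the norms are equal. For the second claim, repeat this at successive critical times.

(2) Use the basis $(e_i^0)$ of Lemma \ref{lem:normal}. Let $\tau^*$ be the first time at which $|z_{ij}e_i^0|_\tau=|e_j^0|_\tau$ for some $i,j$. For $\tau\le\tau^*$ both bases of that lemma are orthogonal for $b_\tau$, since they are related by a triangular matrix. So the transition matrix of $\gr b_\tau$ is given by the reduction $\bar z$ of $z$. For $\tau<\tau^*$ we have $\bar z=0$, so this is a flow line.

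At a finite $\tau^*$ we have $\bar z\ne0$, and $\gr b_{\tau^*}$ is filtered with quotients $\cO(d_i)$. Choose a nonzero column $j$ of $\bar z$ with $d_j$ minimal. It defines a nonsplit extension of $\cO(d_j)$ by $\bigoplus_{d_i<d_j}\cO(d_i)$, which is a subbundle of $\gr b_{\tau^*}$. Hence
\[
h^0\big((\gr b_{\tau^*})(-d_j)\big)<\sum\nolimits_ih^0(\cO(d_i-d_j)),
\]
and Lemma \ref{lem:height} applies.

(3) If $\tau^*=\infty$, then $z_{ij}=0$ whenever $w_i\ne w_j$.
\end{proof}

\subsection{Compatibility with $G$}\label{par:G}

The bundle $\gr b$ of a $G$-norm need not come from a $G$-bundle. We show that it does so up to a bounded error.

\begin{proposition}\label{prop:approx}
There is an effective divisor $\Delta$ on $\PP^1_k$ with the following property. For every normed bundle $(E,b)$ we have
\[
\cW(-\Delta)\subset\gr b\subset\cW(\Delta),
\]
where $\cW$ is a conjugate under $G_{\rm ad}(\kappa)$ of $\bigoplus_\gamma\g_\gamma\otimes\cO_{\PP^1_{k_1}}(\langle\gamma,\mu\rangle\infty)$, for some $\mu\in X_*(T)$.
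\end{proposition}
\begin{proof}
Let $\mathcal R$ be the unit lattice of $f_*\cO_X$. Choose a homogeneous form $\delta$, nonzero modulo $\vp$, such that $\mathcal R$ is free and \'etale over the affine scheme $\PP^\circ=\{\delta\ne0\}\subset\PP$, and $f(D)\cap\PP^\circ=\emptyset$.

The adjoint representation of $G_{\rm ad}$ is a closed immersion. So the Weil restriction $\mathbf G$ of $G_{\rm ad}$ from $\mathcal R$ to $\PP^\circ$ is a closed reductive subgroup of $\GL(\mathcal R\otimes\g)=\GL_M$. The quotient $\mathbf Q=\GL_M/\mathbf G$ is smooth and affine over $\PP^\circ$ \cite[6.12]{CS}. Fix generators $\varphi_1,\dots,\varphi_l$ of its coordinate ring.

Let $b$ be given by $\beta$, and choose $e\geq1$ with $e\beta\in X_*(T)$. Extend scalars to $O'=O[\vp^{1/e}]$. The unit lattice $\cV'$ over $\PP^1_{O'}$ has special fibre $\gr b$. Its completion at $\eta$ is the conjugate of the standard lattice by $(e\beta)(\vp^{-1/e})$.

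Let $\mathfrak p$ be a closed point of the special fibre, and choose a basis of $\cV'$ near $\mathfrak p$. The structure of $E$ as a $G_{\rm ad}$-bundle then gives a rational section $\sigma$ of $\mathbf Q$. It is regular at $\eta$ and on the generic fibre of $\PP^\circ$.

Consider a geometric point of the generic fibre where $\delta=0$, with formal parameter $t'$. All $E\in\Bun$ are isomorphic over the formal neighbourhood of its preimage. So $\sigma$ lies in one fixed orbit of $\GL_M(\overline F[[t']])$, and the pole orders of the $\varphi_i(\sigma)$ are bounded independently of $E$, $b$ and $e$. By normality there is thus a constant $c_1$ such that all $\delta^{c_1}\varphi_i(\sigma)$ are regular at $\mathfrak p$.

Now reduce modulo $\vp^{1/e}$. Let $k_{\mathfrak p}$ be the completion of $k(t)$ at $\mathfrak p$. The point $\bar\sigma\in\mathbf Q(k_{\mathfrak p})$ lies in a fixed compact set. It also lies in the $\GL_M(k_{\mathfrak p})$-orbit of the base point, by the description of $\cV'$ at $\eta$. As $\GL_M\to\mathbf Q$ is smooth, this orbit is open and closed and the orbit map is open. So $\bar\sigma$ lifts to a fixed compact subset of $\GL_M(k_{\mathfrak p})$. If $\mathfrak p\in\PP^\circ$, then $\bar\sigma$ is integral, and it has an integral lift by Lang's theorem and Hensel's lemma.

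Thus at each $\mathfrak p$ the lattice $\gr b$ is within a bounded distance of a $\mathbf G(k_{\mathfrak p})$-conjugate of the standard lattice. The distance is $0$ outside the finite set $\{\delta=0\}$. These conjugates form the adjoint bundle $\cW$ of a generically trivial $G_{\rm ad}$-bundle on $\PP^1_{k_1}$. By the theorem of Grothendieck and Harder \cite{Har}, such a bundle comes from a cocharacter $\mu$.
\end{proof}

Put $c=\deg\Delta$ and $C=3c+1$. Let $\Phi$ be the set of linear forms $\pm(x_i-x_j)$ and $\pm(x_i+x_j-x_l)$ on $\mathbb R^M$. It includes the coordinates $\pm x_i$. The kernels of these forms cut $\mathbb R^M$ into finitely many pointed rational cones.

Choose an integral generator of each of their extremal rays, divisible by the order of the centre of the simply connected cover of $G$. Call this finite set $\Omega$. \emph{We take $\ell$ to be the largest absolute value of a coordinate of an element of $\Omega$.}

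A type $d$ is a nonnegative combination of the generators of a cone containing it. There is $h_0$ such that, if $d$ has height $>h_0$, some generator $w\in\Omega$ has coefficient $>C$. Every $\varphi\in\Phi$ has constant sign on the cone, so
\begin{equation}\label{eq:w}
\varphi(w)>0\ \Longrightarrow\ \varphi(d)>C\qquad(\varphi\in\Phi).
\end{equation}
For each type $d$ of height $>h_0$ we fix such a $w$, and we use it to define the flow.

\begin{lemma}\label{lem:G}
Let $(E,b)$ have height $>h_0$. Then every $b_\tau$ on its flow line is a $G$-norm. Moreover, the multiset $\{w_i\}$ is stable under $w_i\mapsto-w_i$.
\end{lemma}
\begin{proof}
Let $d'$ be the type of $\cW$, as a bundle on $\PP^1_k$. Write $\cW^{\ge r}$ for the generic fibre of the sum of the line bundles of degree $\ge r$ in $\cW$. Proposition \ref{prop:approx} gives
\[
(\gr b)^{\ge r+c}\subset\cW^{\ge r}\subset(\gr b)^{\ge r-c}.
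\]
Hence $|d_i-d_i'|\le c$. Moreover the two filtrations agree at every gap $d_i-d_{i+1}>2c$. By \eqref{eq:w}, that includes every gap where $w$ jumps.

For a weight $\gamma$, choose $i$ with $d_i'=\langle\gamma,\mu\rangle$ and put $w(\gamma)=w_i$. By \eqref{eq:w}, every $\varphi\in\Phi$ with $|\varphi(d)|\le3c$ vanishes at $w$. So $w(\gamma)$ is well defined, and $w(\gamma+\gamma')=w(\gamma)+w(\gamma')$ whenever $\gamma+\gamma'$ is a weight. Thus $w(\gamma)=\langle\gamma,\nu\rangle$ for some $\nu\in X_*(T)$. This proves the last claim. It also shows that the $w$-filtration of $\g\otimes\kappa$ is defined by a conjugate of $\nu$. So its stabilizer in $G_{\rm ad}$ is a parabolic subgroup $P$ over $\kappa$.

The grading of $\gr b$ is given by the restriction $\theta$ of $e\beta$ to the group scheme of $e$-th roots of unity. The $w$-filtration is graded, so $P$ is a $\theta$-fixed point of its flag variety. Let $G_\theta$ be the connected centralizer of $\theta$. Its roots are the $\gamma$ with $\langle\gamma,\beta\rangle\in\Z$.

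Since $\theta$ is diagonalizable, the orbits of $G_\theta$ on the fixed locus are open. Hence they are closed, and each of them is a flag variety of $G_\theta$ through a $T$-fixed point. By the Bruhat decomposition, a product of root elements of $G_\theta(\kappa)$ conjugates $P$ to a parabolic subgroup containing $T$. These root elements lift to elements of $G(\KK_1)$ which preserve $b$.

After changing the trivialization by this lift, and replacing $\nu$ by a Weyl conjugate, the weight basis gives an adapted basis. The norms that it defines are the $G$-norms attached to $\beta+\tau\nu$. By Lemma \ref{lem:flow}.(1) they agree with $b_\tau$ up to the first critical time. We repeat the argument at successive critical times.
\end{proof}

\subsection{The basic relation}

Let $(E,b)$ have height $>h_0$. Put $b'=b_{\min(1,\tau^*)}$. This norm is within a factor $q^\ell$ of $b$. Let $\bb$ and $\bb'$ be the two unit lattices, and put
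\[
\mathfrak c=\bb\cap\bb',\qquad W^-=\bb/\mathfrak c,\qquad W^+=\bb'/\mathfrak c .
\]
For $u\in H^1(W^-)$, we call $(E_u,b')$ a \emph{successor} of $(E,b)$.

\begin{lemma}\label{lem:step}
\begin{enumerate}
\item We have
\begin{equation}\label{eq:step}
e(E,b)=q^{(\chi(W^+)+\chi(W^-))/2}\sum_{u\in H^1(W^-)}e(E_u,b').
\end{equation}
\item For $z\in C^1(\bb)$, the norms $b_\tau$ with $\tau\le\min(1,\tau^*)$ also form a flow line on $E_z$. The successors have smaller height if $\tau^*\le1$, and type $d$ otherwise.
\item Every normed bundle equivalent to $(E_u,b')$ is isomorphic to $(E_z,b')$, for some $z\in C^1(\bb)$ with image $u$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The lattices $\bb,\bb',\mathfrak c$ are diagonal in the bases of Lemma \ref{lem:normal}, and the transition matrix is triangular. So $W^+$ is filtered by line bundles $\cO(d_i)$ on $\PP^1_k$ with $w_i>0$, and $W^-$ by those with $w_i<0$. By \eqref{eq:w} we have $d_i>C$ in the first case and $d_i<-C$ in the second. Hence
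\[
H^1(W^+)=0,\qquad H^0(W^-)=0.
\]
Lemma \ref{lem:sub}.(2) now gives
\[
e(E,\bb)=q^{\chi(W^-)/2}\sum\nolimits_ue(E_u,\mathfrak c),\qquad
e(E_u,\bb')=q^{-\chi(W^+)/2}e(E_u,\mathfrak c).
\]

(2) This follows from (R2) and Lemma \ref{lem:flow}.

(3) As $H^1(W^+)=0$, a linear frame for $\mathfrak c$ on $E_u$ is also a frame for $\bb'$. By Lemma \ref{lem:straight}, every regluing of $(E_u,b')$ is isomorphic to a regluing by an element of $C^1(\mathfrak c)$. That does not change the image $u$.
\end{proof}

Fix a type $d$ of height $>h_0$. Let $\cS^<$ be the $K$-span of the vectors $e(\cdot,\cdot)$ of smaller height.

\begin{lemma}\label{lem:tree}
Let $(E,b)$ have type $d$, and suppose that $e(E,b)\notin\cS^<$. Then $(E,b)$ is equivalent to some $(E',b)$ with $\tau^*=\infty$, such that $e(E',b_j)\notin\cS^<$ for all integers $j\ge0$.
\end{lemma}
\begin{proof}
By \eqref{eq:step} we can choose successors one after another, all with vectors outside $\cS^<$. They have type $d$. Let $P_0,P_1,\dots$ be their equivalence classes, starting with that of $(E,b)$.

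Fix a frame $s$ for $\bb$. Let $A_j$ be the set of $a\in O^N$ such that $(E_{s(a)},b)$ has $\tau^*>j$, and $(E_{s(a)},b_i)\in P_i$ for all integers $0\le i\le j$. By Lemma \ref{lem:step}.(2,3), every member of $P_{i+1}$ is reached at time $1$ from a member of $P_i$. Together with Lemma \ref{lem:straight}, this shows that $A_j\ne\emptyset$.

If $a'\equiv a\pmod{\vp^{j\ell}}$, then $E_{s(a')}$ is a regluing of $E_{s(a)}$ by an element of $\vp^{j\ell}C^1(\bb)$. For $a\in A_j$, this element lies in the unit lattices of $b_0,\dots,b_j$. By Lemma \ref{lem:step}.(2), $A_j$ is therefore a union of cosets of $\vp^{j\ell}O^N$. So the $A_j$ are nested nonempty compact sets. Take $E'=E_{s(a)}$ with $a\in\bigcap_j A_j$.
\end{proof}

\subsection{Infinite flow lines}

We say that $(E,b)$ is \emph{split} if $\tau^*=\infty$ and there is $\mathsf h\in H^0(X,\g_E)$ with the following property. The operator $\ad\mathsf h$ has eigenspaces $\g_j$ with eigenvalues $j\in\Z$, and $\cV^j=\g_j$ is a decomposition as in Lemma \ref{lem:flow}.(3).

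\begin{lemma}\label{lem:ray}
If $\tau^*=\infty$, then $(E,b_\tau)$ is split for all large $\tau$.
\end{lemma}
\begin{proof}
Put $\cF^j=\bigoplus_{i\ge j}\cV^i$, with $\cV^i$ as in Lemma \ref{lem:flow}.(3). A vector $\xi$ lies in $\cF^j_\KK$ if and only if $q^{j\tau}|\xi|_\tau$ is bounded as $\tau\to\infty$. All $b_\tau$ are $G$-norms. So the $\cF^j$ are $\cO_X$-submodules, and $[\cF^i,\cF^j]\subset\cF^{i+j}$.

Let $\tilde\cF^j$ be their saturations in $\ad E$. The Killing form vanishes on $\tilde\cF^i\times\tilde\cF^j$ for $i+j>0$. The ranks are symmetric by Lemma \ref{lem:G}. So the form induces a perfect pairing on the associated graded bundle of Lie algebras, and this pairing is the Killing form of that bundle. Its fibres are thus semisimple, and the grading derivation is inner. It is given by a global section $\bar{\mathsf h}$ of $\tilde\cF^0/\tilde\cF^1$.

In each fibre, any lift of $\bar{\mathsf h}$ splits the filtration, so $\tilde\cF^0$ is parabolic. At a point of $D$, the Borel subalgebra shares a Cartan subalgebra with $\tilde\cF^0$, and hence contains such a lift. Therefore $\bar{\mathsf h}$ is a section of $\cF^0/\cF^1$. By \eqref{eq:w} and semicontinuity, $H^1(X,\cF^1)=0$. So $\bar{\mathsf h}$ lifts to $\mathsf h\in H^0(X,\cF^0)$, and the eigenspaces $\g_j$ of $\ad\mathsf h$ split the filtration $\cF$.

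There is a linear automorphism $A$ with $A\cV^j=\g_j$ and $(A-1)\cF^j\subset\cF^{j+1}$. The operator norm of $A-1$ for $b_\tau$ tends to $0$. So for large $\tau$, $A$ is an isometry, and we may replace $\cV^j$ by $\g_j$.
\end{proof}

\begin{lemma}\label{lem:split}
If $(E,b)$ is split and has type $d$, then $e(E,b)\in\cS^<$.
\end{lemma}
\begin{proof}
We have $\bb=\bigoplus_j\bb^{(j)}$, with $\bb^{(j)}$ a lattice in $\g_j$, and $\bb'=\bigoplus_j\vp^{-j}\bb^{(j)}$. By the divisibility of $w$, the section $\mathsf h$ is the derivative of a cocharacter of $\Aut(E)$. The value of that cocharacter at $\vp$ gives an isomorphism $(E,b')\cong(E,b)$. So the term $u=0$ of the sum in \eqref{eq:step} is $e(E,b)$ itself.

For $j>0$, the saturations of $\g_j$ and $\g_{-j}$ in $\ad E$ are dual. At a point of $D$, the Borel subalgebra contains $\mathsf h$ and one root space out of each opposite pair. So $\chi(\g_j)+\chi(\g_{-j})=(2-2g-m)\operatorname{rk}\g_j$, where ranks are taken on $X$. Hence
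\begin{equation}\label{eq:exp}
\chi(W^+)+\chi(W^-)=-(2g-2+m)\sum\nolimits_{j>0}j\operatorname{rk}\g_j<0 .
\end{equation}
It therefore suffices to show that $e(E_u,b')\in\cS^<$ for $u\ne0$. By Lemmas \ref{lem:tree} and \ref{lem:step}, this follows from the next claim.

\emph{Claim. If $z\in C^1(\bb)$ and $(E_z,b)$ has $\tau^*=\infty$, then $z$ maps to $0$ in $H^1(W^-)$.}

For $j>0$ we have $H^1(\bb^{(j)})=0$. For $j<0$ we have $H^0(\bb^{(j)}/\vp)=0$, so $H^1(\bb^{(j)})$ is free. Choose cochains which represent a basis of it. By Lemma \ref{lem:straight} we may assume that $z=z^-*z^0$. Here $z^0\in C^1(\bb^{(0)})$, and $z^-=\sum_{j<0}z_j$ with $z_j$ a combination of the chosen cochains. This replacement does not change the image in $H^1(W^-)$. We will show that $z^-=0$.

The regluing preserves $\bigoplus_{i\le j}\g_i$, which gives subbundles $\cG^j\subset\g_{E_z}$. Let $\cF$ be the filtration of $\g_{E_z}$ from the proof of Lemma \ref{lem:ray}. The filtrations $\cF$ and $\cG$ are opposite on $\gr b$. By Nakayama's lemma they are opposite on $\g_{E_z}$. So $\g_{E_z}=\bigoplus_j(\cF^j\cap\cG^j)$ is a grading of Lie algebras.

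Take the global section of $\cF^0$ constructed in Lemma \ref{lem:ray}, and let $\mathsf h'$ be its component of degree $0$. Then $\mathsf h'$ is a section of $\cG^0$ which acts by $j$ on $\cG^j/\cG^{j-1}$. So over $X_i$ we have $\mathsf h'=\mathsf h+\xi_i$, with $\xi_i=\sum_{j<0}\xi_{i,j}$ and $\xi_{i,j}$ a section of $\g_j$. On $X_{01}$ these satisfy
\[
\mathsf h+\xi_0=\exp(\vp^n\ad z^-)\exp(\vp^n\ad z^0)(\mathsf h+\xi_1).
\]
Fix $j<0$, and suppose that $z_{j'}$, $\xi_{0,j'}$ and $\xi_{1,j'}$ vanish for $j<j'<0$. The component of degree $j$ is
\[
\xi_{0,j}-\exp(\vp^n\ad z^0)\xi_{1,j}=-j\vp^nz_j .
\]
So $z_j$ is a coboundary for the bundle $\g_j$ reglued by $z^0$. That regluing does not change $\bb^{(j)}/\vp$. Hence the reglued bundle has no global sections, and the chosen cochains still form a basis of its $H^1$. It follows that $z_j=0$ and $\xi_{0,j}=\xi_{1,j}=0$. The claim follows by descending induction on $j$.
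\end{proof}

\emph{Proof of Theorem \ref{thm:lower}.}
Suppose that $e(E,b)\notin\cS^<$, and take $E'$ as in Lemma \ref{lem:tree}. By Lemma \ref{lem:ray}, $(E',b_j)$ is split for large $j$. Then $e(E',b_j)\in\cS^<$ by Lemma \ref{lem:split}, a contradiction. \qed

\section{Rationality of the spectrum}\label{sec:5}

\subsection{The Schwartz space}\label{par:S}

We can now prove Theorem \ref{T1}.

By Theorem \ref{thm:lower} and induction on the height, $\cS_{f,n}$ is spanned by the vectors $e(E,b)$ of height at most $h_0$. By Proposition \ref{prop:finite} there are finitely many of those. So $\cS_{f,n}$ is finite dimensional, and it is defined over $K$. Part (1) now follows from Proposition \ref{prop:Hecke}.

For part (2) we argue as in \cite{KSV}. The group $\Aut(\C/K)$ acts semilinearly on $\cS$ and on its dual, and commutes with the Hecke operators. So it permutes the systems of eigenvalues. An eigenvector in $\cS$ lies in one of the finite dimensional subspaces of part (1). An eigenvector in the dual is nonzero on one of them. That subspace, or its dual, carries only finitely many systems of eigenvalues, and these are permuted by $\Aut(\C/K)$. So each system has a finite orbit, and takes values in a finite extension of $K$. \qed

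\subsection{Square-integrable half-densities}\label{par:L2}

We turn to Theorem \ref{T2}. We cannot simply map $\cS$ to $\cH$, because the relevant integrals might diverge. (For $\mathrm{PGL}_2$ and $\PP^1$, see \cite{KP} on this question.) We use positivity instead.

Let $\mu$ be a positive $\Lambda$-valued measure on a versal family over $V$. The preimage of $\Bun^\circ$ has full measure in $V$, and it maps submersively to $\Bun^\circ(F)$. Integration along the fibres gives a half-density on $\Bun^\circ(F)$ with values in $[0,\infty]$. Let $\rho(E,b)$ be the half-density obtained from the measure that defines $e(E,b)$.

Lemma \ref{lem:sub}, Proposition \ref{prop:Hecke}.(1) and \eqref{eq:step} were derived by subdividing positive measures, pushing them forward, and integrating them over $Y(F)$. By Tonelli's theorem, they remain true with $\rho$ in place of $e$. A Hecke operator which is bounded on $\cH$ is given by its defining integral on nonnegative elements of $\cH$, by monotone convergence.

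Call $(E,b)$ \emph{good} if $\rho(E,b)\in\cH$. This depends only on the equivalence class. The coefficients in \eqref{eq:step} are positive, so successors of good normed bundles are good. Likewise, if $T_{\lambda,x}\in\mathcal T$ and $(E,b)$ is good, then the $(E^y,b)$ in Proposition \ref{prop:Hecke}.(1) are good.

The proof of Theorem \ref{thm:lower} involves only iterated successors, up to equivalence. So it applies to the $\rho(E,b)$ with $(E,b)$ good. For fixed $f$ and $n$, their $K$-span is therefore finite dimensional and stable under $\mathcal T$. Let $\cH_K\subset\cH$ be the sum of these spaces over all $f$ and $n$.

Consider a locally constant half-density supported near a point of $\Bun^\circ(F)$. The proof of Proposition \ref{prop:Hecke}.(2) writes it as a combination of $\rho(E,b)$ whose families lie over a compact subset of $\Bun^\circ(F)$. Such $(E,b)$ are good. So the complex span of $\cH_K$ contains all test functions. This proves part (1), and shows that the span is dense in $\cH$.

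Suppose now that the operators in $\mathcal T$ are normal and commute. They are diagonalizable on each finite dimensional invariant subspace. So the complex span of $\cH_K$ has an orthonormal basis of joint eigenvectors. This is a basis of $\cH$, and every system of eigenvalues in $\cH$ occurs in it.

It remains to show that $\cH_K\otimes_K\C\to\cH$ is injective, for then the argument of Paragraph \ref{par:S} applies. It suffices to see that $\rho(E,b)$ is $K$-valued wherever it is finite, in algebraic trivializations.

Push the defining measure forward to $Z(F)$. A value of $\rho(E,b)$ is then an integral over a free $\GL_r(F)$-orbit. Locally on the closure of the orbit, the integrand is a $K$-valued constant times $|\omega|^{1/2}$, for a rational section $\omega$ of the square of the canonical bundle. The support is compact. On a log resolution of the closure, the integral becomes a finite sum of products of geometric series whose ratios are powers of $q^{1/2}$. If it converges, it lies in $K$. \qed

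\end{document}
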